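\documentclass{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\opt}{\mathrm{opt}}

\title{A Tight Stationary Prophet Inequality\\ for Many Goods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We study the stationary prophet inequality problem. Perishable goods of several types arrive according to Poisson processes, and so do buyers, who must be served on arrival. The benchmark is an omniscient algorithm that knows all arrivals and all perishing times. The optimal competitive ratio is known to be $1/2$ for one type of good. For many types, the best guarantee we know of is slightly above $1-1/\sqrt{e}\approx 0.393$, even for unit-demand buyers. We prove that static item prices attain the optimal ratio $1/2$ for any number of types and for all gross substitutes valuations. The same proof gives the optimal ratio $1/2$ for dynamic matching with abandonment in general graphs with arbitrary departure rates. Both results extend from exponential lifetimes to all lifetimes that are new better than used.
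\end{abstract}

\section{Introduction}
In organ exchanges, ride-hailing platforms and markets for perishable goods, participants keep arriving, and they leave without notice if they wait too long. An early match may use up someone who would have been more valuable later, while a late match may never happen. Aouad and Sar{\i}ta\c{c}~\cite{AS22} and Collina et al.~\cite{CILLN20} studied this tradeoff in a continuous-time model with Poisson arrivals and exponential departures. Kessel et al.~\cite{KSSW22} named its buyer-and-seller version the \emph{stationary prophet inequality problem}.

In this problem, units of good $i$ reach a seller at rate $\lambda_i$, and each unit perishes after a random time that the seller does not know in advance. Buyers of type $j$ arrive at rate $\lambda_j$ and have a valuation $v_j$ over bundles of goods. When a buyer arrives, the seller irrevocably gives her a bundle, possibly empty, from the current stock. The seller wants to maximize the long-run value per unit of time. An algorithm is \emph{$c$-competitive} if it earns at least $c$ times the rate of an omniscient algorithm that sees the whole future.

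Kessel et al.\ showed that the optimal ratio for a single good is $1/2$. With several goods the stock levels become correlated, because a buyer who cannot get one good turns to another. The known guarantees for this case are all smaller than $1/2$ unless the perishing rates are equal. In this paper we show that having several goods costs nothing.

\subsection{Our Results}
Our main theorem determines the optimal ratio. It covers all gross substitutes valuations, a class that contains unit-demand valuations and additive valuations subject to a matroid constraint.

\begin{theorem}\label{thm:goods}
Consider the stationary prophet inequality problem with any number of goods, arbitrary arrival and perishing rates, and gross substitutes buyers. There are static prices, one for each good, such that letting every buyer purchase a utility-maximizing bundle is $1/2$-competitive.
\end{theorem}

The proof also applies to \emph{dynamic matching}, where every agent may wait and any two types may be compatible.

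\begin{theorem}\label{thm:match}
Consider edge-weighted dynamic matching on a general graph, with arbitrary arrival and departure rates. There is a deterministic $1/2$-competitive algorithm in which each type has a fixed ranked list of acceptable types, and each arriving agent is matched to the best acceptable agent who is waiting, if there is one.
\end{theorem}

The constant $1/2$ is best possible in both theorems~\cite{KSSW22}. Neither theorem needs memoryless lifetimes. It is enough that each type's lifetime be \emph{new better than used} (NBU). Exponential and deterministic lifetimes are NBU, as are all lifetimes with increasing hazard rate.

The prices come from Brouwer's theorem, and we do not know how to find them in polynomial time. Section~\ref{sec:compute} gives an explicit recursion for time-varying prices that lose only an arbitrarily small additive term. Appendix~\ref{app:pairs} strengthens Theorem~\ref{thm:match} to a guarantee for all pairs of types at once.

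\subsection{Previous Work}
\textbf{Stationary Prophet Inequalities:} For many goods and unit-demand buyers, the algorithm of Collina et al.~\cite{CILLN20} is $1/8$-competitive. This was raised to about $0.267$ by Kessel et al.~\cite{KSSW22} and to $1-1/\sqrt e$ by Patel and Wajc~\cite{PW24}. AmaniHamedani et al.~\cite{AAPS24} improved the last bound by a small constant. Patel and Wajc also introduced buyers with combinatorial constraints. They reduced that problem to offline contention resolution, which gives a constant below $1/2$ for matroids.

\textbf{Dynamic Matching with Abandonment:} The ratio $1/8$ of~\cite{CILLN20} holds in general graphs. Aouad and Sar{\i}ta\c{c}~\cite{AS22} gave constant-factor guarantees against the weaker benchmark of the best online algorithm. The work closest to ours is that of Arnosti and Simon~\cite{AS25}. They proved that a greedy algorithm is $1/2$-competitive when all types have the same departure rate, and also when the graph is bipartite and the rate is the same within each side.

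\begin{remark}
The main lemma of~\cite{AS25} bounds the probability that some type in a given set is waiting, provided that these types share a departure rate. Our Lemma~\ref{lem:charge} plays the same role. It allows a different lifetime distribution for every type, and it applies to every monotone submodular function of the waiting agents.
\end{remark}

\textbf{Posted Prices and Offline Bounds:} Splitting welfare into revenue and buyer surplus is the standard way to analyze posted prices; see Feldman et al.~\cite{FGL15}. The idea of choosing item prices by a fixed point that makes their sum equal to a surplus term is due to Correa et al.~\cite{CCFPW22}. Our bound on the omniscient algorithm is the dual form of a familiar constraint: an agent can be matched into a set only as often as some member of the set is present. Such constraints were used for query-commit matching in~\cite{CTT12,GKS19} and for the present model in~\cite{AAPS24,AS25}.

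\begin{remark}
Assumptions on lifetimes also appear in prophet inequalities with a random horizon. There no constant ratio is possible for general horizon distributions~\cite{HKS07}, while $1/2$ is possible under an increasing hazard rate~\cite{ABGMW20}.
\end{remark}

\subsection{Informal Description of the Proof Technique}
Fix the prices, and let $U$ be the rate at which buyers would earn surplus if purchases never depleted the stock. The omniscient algorithm earns at most $U$ plus the rate at which the total price of arriving goods grows. Our algorithm earns its revenue plus the actual surplus. The actual surplus falls short of $U$ because every sale harms later buyers.

This harm depends on the rest of the stock, whose distribution is hard to describe. However, goods are substitutes, so the harm can only grow if we ignore every other unit that had arrived by the time of the sale. The sold unit then competes only with goods that arrive \emph{after} the sale. Those goods are independent of everything the algorithm has done so far. This bounds the expected harm of selling a unit of good $i$ by a number $\Psi_i$ that does not depend on the stock.

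The same numbers account for all of $U$. Build the undepleted stock by adding its units from the newest to the oldest. Each unit then contributes its marginal value with respect to the later arrivals, and so $\sum_i\lambda_i\Psi_i=U$.

We choose prices with $p_i=\Psi_i$. Every sale now pays for the harm it does, so the algorithm earns at least $U$. The omniscient algorithm earns at most $U+\sum_i\lambda_ip_i=2U$.

\section{Preliminaries}
\subsection{The Model}
There are $n$ types of agents. Agents of type $i$ arrive on $[0,\infty)$ according to a Poisson process of rate $\lambda_i>0$. Each has a lifetime $L\ge0$ with survival function $S_i(t)=\Prob(L>t)$ and finite mean $m_i$. All arrival processes and lifetimes are independent. An agent who arrives at time $a$ is \emph{present} during $[a,a+L)$, whatever the algorithm does with it. We assume throughout that lifetimes are NBU, which means that
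\begin{equation}\label{eq:nbu}
S_i(a+t)\le S_i(a)\,S_i(t)\qquad\text{for all } a,t\ge0 .
\end{equation}
Exponential lifetimes satisfy \eqref{eq:nbu} with equality. So do \emph{impatient} types, for which $S_i\equiv0$.

A \emph{deal} consists of an agent and a nonempty bundle of earlier agents who are present when it arrives. If the agent has type $j$ and the bundle is $B$, the deal has value $v_j(B)\ge0$, which depends only on the types in $B$. Every agent takes part in at most one deal. We consider two markets.
\begin{itemize}
\item In a \emph{goods market}, every type is a good or a buyer, and buyers are impatient. A deal consists of a buyer and a bundle of goods. On every finite set of units, $v_j$ is a monotone gross substitutes valuation~\cite{KC82} with $v_j(\emptyset)=0$.
\item In a \emph{matching market}, every bundle is a single agent. Matching an agent of type $j$ to an earlier agent of type $i$ has value $r_{ij}\ge0$. We allow $i=j$.
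\end{itemize}

An online algorithm knows the parameters and observes arrivals and departures as they happen. Let $\ALG_T$ be the value of the deals it makes by time $T$. Let $\OPT_T$ be the largest value of a family of disjoint deals among the agents who arrive by time $T$, and put $\opt=\limsup_{T\to\infty}\E[\OPT_T]/T$. The algorithm is $c$-competitive if $\liminf_{T\to\infty}\E[\ALG_T]/T\ge c\cdot\opt$.

\subsection{Definitions}
We identify a finite set of agents with its vector of type counts in $\mathbb{Z}_{\ge0}^n$, and write $e_i$ for the $i$th unit vector. When the algorithm makes a deal, all its participants are \emph{removed}, including the one who has just arrived. The \emph{pool} $X_u$ consists of the agents who arrived before time $u$, are present at $u$, and were not removed before $u$.

Let $\Lambda=\sum_i\lambda_i$, and let $R$ be the largest value of a deal whose bundle is a single agent. Define
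\[
\rho_i(s)=\lambda_i\int_0^sS_i(t)\,dt,\qquad \rho_i=\rho_i(\infty)=\lambda_im_i .
\]
For $y\in\mathbb{R}_{\ge0}^n$, let $Z(y)$ be a vector of independent Poisson variables with means $y_i$. By Poisson thinning, the agents who arrive during $(u-s,u)$ and are present at $u$ are distributed as $Z(\rho(s))$, for $0\le s\le u$.

We call $g:\mathbb{Z}_{\ge0}^n\to\mathbb{R}$ \emph{diminishing} if $g(0)=0$ and every marginal $g(x+e_i)-g(x)$ is nonnegative and nonincreasing in $x$. Its \emph{Poisson extension} $G(y)=\E[g(Z(y))]$ is continuously differentiable, with
\[
\partial_iG(y)=\E\big[g(Z(y)+e_i)-g(Z(y))\big].
\]

Prices are taken from the box $\mathcal K=\prod_i[0,\Lambda Rm_i]$. In particular, impatient types have price zero. For $p\in\mathcal K$ let $p(B)$ be the total price of a bundle $B$. The \emph{surplus} of type $j$ from a set $x$ of agents is
\[
f_j^p(x)=\max\Big\{0,\ \max_{B}\big(v_j(B)-p(B)-p_j\big)\Big\},
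\]
where $B$ ranges over the bundles in $x$ with which type $j$ can make a deal. If there is no such bundle, the surplus is zero. Put $g_p=\sum_j\lambda_jf_j^p$, let $G_p$ be its Poisson extension, and let $U(p)=G_p(\rho)$.

\begin{lemma}\label{lem:dim}
For every $p\in\mathcal K$, the function $g_p$ is diminishing and its marginals are at most $\Lambda R$.
\end{lemma}
\begin{proof}
Each $f_j^p$ is nondecreasing and vanishes at $0$. In a matching market, $f_j^p(x)$ is the maximum of $(r_{ij}-p_i-p_j)^+$ over the types $i$ that occur in $x$, so its marginals are nonincreasing.

In a goods market, $f_j^p=0$ if $j$ is a good, and $p_j=0$ if $j$ is a buyer. We use the following theorem of Ausubel and Milgrom~\cite{AM02}: if $v$ is a gross substitutes valuation on a finite set, then its indirect utility $q\mapsto\max_B(v(B)-q(B))$ is a submodular function of the price vector $q$. Given a subset $A$ of a finite set of units, price the units of $A$ by $p$ and all other units at one sufficiently large number. The indirect utility is then $f_j^p(A)$. Unions and intersections of subsets correspond to coordinatewise minima and maxima of these price vectors. Hence $f_j^p$ is submodular on every finite set of units, so its marginals are nonincreasing.

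In both markets, every marginal of $f_j^p$ is at most $\max_i f_j^p(e_i)\le R$. \qed
\end{proof}

\subsection{Charging Technique}
The next lemma bounds the harm done by removals. It makes no assumption on how the algorithm chooses whom to remove.

\begin{lemma}\label{lem:charge}
Let $g$ be diminishing, with Poisson extension $G$, and define
\[
\phi_i(s)=S_i(s)\,\partial_iG(\rho(s)).
\]
Then for every $u\ge0$,
\begin{equation}\label{eq:telescope}
\sum_i\lambda_i\int_0^u\phi_i(s)\,ds=G(\rho(u)).
\end{equation}
Moreover, every online algorithm that makes deals only at arrival times satisfies
\begin{equation}\label{eq:charge}
\E[g(X_u)]\ \ge\ G(\rho(u))-\E\Big[\sum_{b:\ t_b<u}\phi_{i_b}(u-t_b)\Big].
\end{equation}
Here $b$ ranges over the removed agents, $i_b$ is the type of $b$, and $t_b$ is its removal time.
\end{lemma}
\begin{proof}
The function $s\mapsto G(\rho(s))$ is Lipschitz, and its derivative is $\sum_i\lambda_iS_i(s)\,\partial_iG(\rho(s))$ almost everywhere. This gives \eqref{eq:telescope}.

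For \eqref{eq:charge}, let $P$ be the set of all agents who arrived before $u$ and are present at $u$, removed or not. Then $\E[g(P)]=G(\rho(u))$. For $t<u$, let $Y_t$ be the set of agents in $P$ who arrived strictly after $t$.

List the agents removed before $u$ as $b_1,\dots,b_k$ in order of removal, breaking ties arbitrarily. Put $P_\ell=P\setminus\{b_1,\dots,b_\ell\}$, so that $P_0=P$ and $P_k=X_u$. The agents $b_1,\dots,b_\ell$ all arrived by time $t_{b_\ell}$, and therefore $Y_{t_{b_\ell}}\subseteq P_\ell$. Since $g$ is diminishing,
\begin{align}
g(P)-g(X_u)&=\sum_{\ell=1}^k\big(g(P_{\ell-1})-g(P_\ell)\big)\nonumber\\
&\le\sum_{b:\ t_b<u}\mathbf 1[b\in P]\,\big(g(Y_{t_b}+e_{i_b})-g(Y_{t_b})\big).\label{eq:path}
\end{align}

We group the terms of \eqref{eq:path} by the arrival at which the removal occurs. Let $\tau$ be the time of the $h$th arrival. Condition on the random choices of the algorithm and on all arrivals and departures up to $\tau$, and suppose that $\tau<u$. This conditioning determines who is removed at $\tau$. Let $b$ be such an agent, with type $i$ and age $a$.

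If $b$ is the agent who has just arrived, then it lies in $P$ with probability $S_i(u-\tau)$. (By \eqref{eq:nbu} we have $S_i(0)\in\{0,1\}$, so nothing has been learned about its lifetime.) Otherwise, all that is known about its lifetime is that it exceeds $a$. In that case $b$ lies in $P$ with probability
\[
\frac{S_i(a+u-\tau)}{S_i(a)}\ \le\ S_i(u-\tau).
\]

The set $Y_\tau$ is determined by the arrivals after $\tau$ and their lifetimes. Under the conditioning, it is independent of the lifetime of $b$ and distributed as $Z(\rho(u-\tau))$. So the conditional expectation of the term of $b$ in \eqref{eq:path} is at most $\phi_i(u-\tau)$. All terms are nonnegative, so we may sum over $b$ and $h$ to obtain \eqref{eq:charge}. \qed
\end{proof}

\section{Pricing Algorithm for Stationary Markets}
For $p\in\mathcal K$ define
\[
\phi_i^p(s)=S_i(s)\,\partial_iG_p(\rho(s)),\qquad \Psi_i(p)=\int_0^\infty\phi_i^p(s)\,ds .
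\]
The algorithm has two steps. The first is carried out once, before any agent arrives.
\begin{itemize}
\item \textbf{Step 1 (Pricing)}: Choose $p\in\mathcal K$ with $p_i=\Psi_i(p)$ for every $i$.
\item \textbf{Step 2 (Trading)}: Suppose that an agent of type $j$ arrives at time $u$. If $f_j^p(X_u)>0$, make a deal between this agent and a bundle in the pool that attains $f_j^p(X_u)$. Otherwise make no deal.
\end{itemize}
The analysis allows any rule for breaking ties. It also allows deals of surplus exactly zero when no deal has positive surplus.

In a goods market, Step~2 lets each buyer purchase a favorite bundle at the posted prices. In a matching market, type $j$ accepts the types $i$ with $r_{ij}>p_i+p_j$ and ranks them by $r_{ij}-p_i$.

For matching markets, which include the case of unit-demand buyers, the quantities above are explicit. Let $H_j(z)=\{i: r_{ij}-p_i-p_j>z\}$. Then
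\begin{align}
G_p(y)&=\sum_j\lambda_j\int_0^\infty\Big(1-e^{-\sum_{k\in H_j(z)}y_k}\Big)\,dz,\label{eq:explicit}\\
\phi_i^p(s)&=S_i(s)\sum_j\lambda_j\int_0^{(r_{ij}-p_i-p_j)^+}e^{-\sum_{k\in H_j(z)}\rho_k(s)}\,dz.\label{eq:explicitphi}
\end{align}
Each integral over $z$ is a sum of at most $n$ terms.

\section{Analysis}
We first check that Step~1 can be carried out.

\begin{lemma}\label{lem:fixed}
There is $p\in\mathcal K$ with $p=\Psi(p)$. Every such $p$ satisfies $\sum_i\lambda_ip_i=U(p)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:dim} we have $0\le\phi_i^p(s)\le\Lambda R\,S_i(s)$, so $\Psi$ maps $\mathcal K$ into itself. For fixed $x$, the marginal $g_p(x+e_i)-g_p(x)$ is continuous in $p$, and it is bounded by $\Lambda R$. Dominated convergence shows that $\Psi$ is continuous. Brouwer's theorem now gives a fixed point. Letting $u\to\infty$ in \eqref{eq:telescope} gives $\sum_i\lambda_i\Psi_i(p)=U(p)$. \qed
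\end{proof}

Every price vector gives an upper bound on the omniscient algorithm.

\begin{lemma}\label{lem:offline}
For every $p\in\mathcal K$ and $T>0$,
\[
\E[\OPT_T]\le T\Big(\sum_i\lambda_ip_i+U(p)\Big).
\]
\end{lemma}
\begin{proof}
Let $P(t)$ be the set of agents who arrived before $t$ and are present at $t$. Consider a deal between an agent of type $j$ who arrives at time $t$ and a bundle $B$. Since $B\subseteq P(t)$,
\[
v_j(B)\le p_j+p(B)+f_j^p(P(t)).
\]
Each agent is in at most one deal. So $\OPT_T$ is at most the sum of $p_j+f_j^p(P(t))$ over all arrivals up to time $T$, where $j$ and $t$ are the type and time of the arrival. By the compensation formula for Poisson processes, this sum has expectation
\[
T\sum_j\lambda_jp_j+\int_0^T\E[g_p(P(t))]\,dt .
\]
Finally, $\E[g_p(P(t))]=G_p(\rho(t))\le U(p)$. \qed
\end{proof}

We turn to the online algorithm. For later use we allow a deterministic, piecewise constant schedule of prices $p(u)\in\mathcal K$ for $0\le u\le T$. At time $u$, Step~2 then uses $p(u)$. Define
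\begin{equation}\label{eq:WD}
W=\int_0^TG_{p(u)}(\rho(u))\,du,\qquad D_i(t)=\int_t^T\phi_i^{p(u)}(u-t)\,du,
\end{equation}
and let $C=\Lambda R\sum_i\lambda_im_i^2$.

\begin{lemma}\label{lem:online}
For every such schedule,
\begin{align}
\E[\ALG_T]&\ge W+\E\Big[\sum_{b:\ t_b\le T}\big(p_{i_b}(t_b)-D_{i_b}(t_b)\big)\Big],\label{eq:online}\\
W&\ge\int_0^TU(p(u))\,du-C.\label{eq:warm}
\end{align}
\end{lemma}
\begin{proof}
The value of a deal made in Step~2 equals the surplus of the arriving agent plus the prices of all participants. An arrival that leads to no deal has surplus zero. The compensation formula therefore gives
\[
\E[\ALG_T]=\int_0^T\E[g_{p(u)}(X_u)]\,du+\E\Big[\sum_{b:\ t_b\le T}p_{i_b}(t_b)\Big].
\]
For each $u$, apply \eqref{eq:charge} to $g_{p(u)}$, and then integrate over $u$. The total charge to a removed agent $b$ is $D_{i_b}(t_b)$. This proves \eqref{eq:online}.

All partial derivatives of $G_p$ lie in $[0,\Lambda R]$, so every $p\in\mathcal K$ satisfies
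\[
U(p)-G_p(\rho(u))\le\Lambda R\sum_i\lambda_i\int_0^\infty S_i(u+s)\,ds\le\Lambda R\sum_i\lambda_im_iS_i(u).
\]
The last step uses \eqref{eq:nbu}. Integrating over $u$ proves \eqref{eq:warm}. \qed
\end{proof}

Theorems~\ref{thm:goods} and~\ref{thm:match} follow from the next statement by dividing by $T$ and letting $T\to\infty$.

\begin{theorem}\label{thm:finite}
In every goods market and every matching market with NBU lifetimes, the algorithm satisfies, for all $T>0$,
\[
\E[\ALG_T]\ \ge\ T\,U(p)-C\ \ge\ \tfrac12\,\E[\OPT_T]-C .
\]
\end{theorem}
\begin{proof}
The prices are constant, so $D_i(t)=\int_0^{T-t}\phi_i^p(s)\,ds\le\Psi_i(p)=p_i$. Hence the sum in \eqref{eq:online} is nonnegative, and \eqref{eq:warm} gives the first inequality. Lemmas~\ref{lem:fixed} and~\ref{lem:offline} give $\E[\OPT_T]\le2T\,U(p)$, which is the second. \qed
\end{proof}

\subsection{Computing Prices without a Fixed Point}\label{sec:compute}
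The vector $D(t)$ in \eqref{eq:WD} depends only on the prices after time $t$. We can therefore set prices backwards in time. Given $\varepsilon>0$, let
\[
\kappa=1+\Lambda\max_im_i,\qquad\delta=\frac{\varepsilon}{3\Lambda\kappa},\qquad N=\Big\lceil\frac{3\kappa^3}{\varepsilon^2}\Big\rceil,\qquad T=N\delta .
\]
For $k=N,N-1,\dots,1$, set $p(t)=D(k\delta)$ on the interval $[(k-1)\delta,k\delta)$. These vectors lie in $\mathcal K$. In a matching market, each of the $N$ steps consists of integrating the explicit functions \eqref{eq:explicitphi}. We run Step~2 with this schedule on consecutive periods of length $T$. In each period we ignore all agents who arrived in earlier periods.

\begin{theorem}
This algorithm earns at least $\frac12\opt-\varepsilon\Lambda R$ per unit of time.
\end{theorem}
\begin{proof}
Put $\eta=\Lambda R\kappa\delta=\varepsilon R/3$. We first show that $|p_i(t)-D_i(t)|\le\eta$ for all $i$ and $t$.

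Let $0\le h\le\delta$. The vectors $Z(\rho(s))\le Z(\rho(s+h))$ can be coupled so that they differ with probability at most $\sum_k(\rho_k(s+h)-\rho_k(s))$. By Lemma~\ref{lem:dim}, every $q\in\mathcal K$ therefore satisfies
\[
0\le\phi_i^q(s)-\phi_i^q(s+h)\le\Lambda R\Big(S_i(s)-S_i(s+h)+\sum_k\big(\rho_k(s+h)-\rho_k(s)\big)\Big).
\]
The right side does not depend on $q$. Its integral over $s\ge0$ is at most $\Lambda Rh(1+\sum_k\rho_k)\le\eta$. For $t'=t+h\le T$ we have
\[
D_i(t)-D_i(t')=\int_t^{t'}\phi_i^{p(u)}(u-t)\,du-\int_{t'}^T\Big(\phi_i^{p(u)}(u-t')-\phi_i^{p(u)}(u-t)\Big)du .
\]
Both integrals lie in $[0,\eta]$, and the claim follows.

The expected number of arrivals in a period is $\Lambda T$, so \eqref{eq:online} gives
\[
\E[\ALG_T]\ge W-\eta\Lambda T .
\]
By Fubini's theorem and \eqref{eq:telescope}, $\sum_i\lambda_i\int_0^TD_i(t)\,dt=W$. Lemma~\ref{lem:offline} shows that $\opt\le\sum_i\lambda_ip_i(u)+U(p(u))$ for each $u$. Integrating this over $u$ and using \eqref{eq:warm}, we get
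\[
T\cdot\opt\le(W+\eta\Lambda T)+(W+C).
\]
Therefore
\[
\frac{\E[\ALG_T]}T\ge\frac{\opt}2-\frac{3\eta\Lambda}2-\frac C{2T}.
\]
The first error term equals $\varepsilon\Lambda R/2$. The second is no larger, because $C\le R\kappa^2$ and $T\ge\kappa^2/(\varepsilon\Lambda)$. \qed
\end{proof}

We close with the matching upper bound. It is due to Kessel et al.~\cite{KSSW22}, and we include a short proof for completeness.

\begin{proposition}
For every $c>1/2$ there is an instance with one good, exponential lifetimes and unit-demand buyers on which no online algorithm is $c$-competitive.
\end{proposition}
\begin{proof}
Let the good arrive at rate $\varepsilon$ and perish at rate $1$. \emph{Low} buyers have value $1$ and arrive at rate $1/\varepsilon$. \emph{High} buyers have value $1/\varepsilon$ and arrive at rate $\varepsilon$. This instance is also a matching market.

Fix an online algorithm and let $I=\int_0^T\E|X_t|\,dt$. The expected number of units that perish unsold by time $T$ is $I$. So low buyers contribute at most $\varepsilon T-I$ in expectation. High buyers contribute at most $\int_0^T\Prob(X_t\ne\emptyset)\,dt\le I$. Hence $\E[\ALG_T]\le\varepsilon T$.

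Call a unit \emph{isolated} if no other unit is present at any time during its life. A unit with lifetime $L$ is isolated with probability at least $e^{-\varepsilon(1+L)}$. The omniscient algorithm can give each isolated unit to a high buyer if one arrives during its life, and otherwise to a low buyer if one does. Thus, with $L$ exponential of mean $1$,
\[
\frac{\opt}{\varepsilon}\ge\E\Big[e^{-\varepsilon(1+L)}\Big(\frac{1-e^{-\varepsilon L}}{\varepsilon}+e^{-\varepsilon L}\big(1-e^{-L/\varepsilon}\big)\Big)\Big].
\]
By dominated convergence, the right side tends to $\E[L+1]=2$ as $\varepsilon\to0$. \qed
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABGMW20} Alijani, R., Banerjee, S., Gollapudi, S., Munagala, K., Wang, K.: Predict and match: Prophet inequalities with uncertain supply. Proc. ACM Meas. Anal. Comput. Syst. 4(1) (2020)
\bibitem{AAPS24} AmaniHamedani, A., Aouad, A., Pollner, T., Saberi, A.: Improved approximations for stationary bipartite matching: Beyond probabilistic independence. arXiv preprint (2024)
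\bibitem{AS22} Aouad, A., Sar{\i}ta\c{c}, \"O.: Dynamic stochastic matching under limited time. Operations Research 70(4) (2022)
\bibitem{AS25} Arnosti, N., Simon, F.: Greedy dynamic matching. arXiv preprint (2025)
\bibitem{AM02} Ausubel, L.M., Milgrom, P.R.: Ascending auctions with package bidding. Frontiers of Theoretical Economics 1(1) (2002)
\bibitem{CILLN20} Collina, N., Immorlica, N., Leyton-Brown, K., Lucier, B., Newman, N.: Dynamic weighted matching with heterogeneous arrival and departure rates. In: WINE (2020)
\bibitem{CCFPW22} Correa, J., Cristi, A., Fielbaum, A., Pollner, T., Weinberg, S.M.: Optimal item pricing in online combinatorial auctions. In: IPCO (2022)
\bibitem{CTT12} Costello, K.P., Tetali, P., Tripathi, P.: Stochastic matching with commitment. In: ICALP (2012)
\bibitem{FGL15} Feldman, M., Gravin, N., Lucier, B.: Combinatorial auctions via posted prices. In: SODA (2015)
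\bibitem{GKS19} Gamlath, B., Kale, S., Svensson, O.: Beating greedy for stochastic bipartite matching. In: SODA (2019)
\bibitem{HKS07} Hajiaghayi, M., Kleinberg, R., Sandholm, T.: Automated online mechanism design and prophet inequalities. In: AAAI (2007)
\bibitem{KC82} Kelso, A.S., Crawford, V.P.: Job matching, coalition formation, and gross substitutes. Econometrica 50(6) (1982)
\bibitem{KSSW22} Kessel, K., Saberi, A., Shameli, A., Wajc, D.: The stationary prophet inequality problem. In: EC (2022)
\bibitem{PW24} Patel, N., Wajc, D.: Combinatorial stationary prophet inequalities. In: SODA (2024)
\end{thebibliography}

\appendix
\section{Matching Every Pair at Half the Omniscient Rate}\label{app:pairs}
Consider a matching market. Let $x_{ij}$ be the long-run rate at which some algorithm, possibly omniscient, matches agents of type $j$ to earlier agents of type $i$. Each agent is matched at most once, and an agent can be matched into a set $H$ of types only if some type in $H$ is present when it arrives. Hence, for all types $i,j$ and all sets $H$,
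\begin{equation}\label{eq:lp}
\sum_k(x_{ik}+x_{ki})\le\lambda_i,\qquad\sum_{k\in H}x_{kj}\le\lambda_j\Big(1-e^{-\sum_{k\in H}\rho_k}\Big).
\end{equation}

A \emph{list algorithm} gives each type a ranked list of acceptable types. It matches each arriving agent to the oldest waiting agent of the best acceptable type in the pool. There are finitely many list algorithms. Each of them regenerates whenever an arrival finds nobody present, and these cycles have finite mean length because the $m_i$ are finite. By the renewal-reward theorem, each list algorithm $\pi$ has a vector $y^\pi$ of long-run matching rates.

The next proof uses duality to pass from a weighted guarantee to a distribution over priority orders. Costello et al.~\cite{CTT12} used the same step for a single vertex with independent edges.

\begin{theorem}
For every $x\ge0$ that satisfies \eqref{eq:lp}, there is a distribution over list algorithms such that $\E_\pi[y^\pi_{ij}]\ge x_{ij}/2$ for all $i$ and $j$.
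\end{theorem}
\begin{proof}
Suppose not. The vectors that are dominated by a convex combination of the $y^\pi$ form a closed convex set, and this set does not contain $x/2$. A separating hyperplane gives weights $r\ge0$ such that $r\cdot y^\pi<r\cdot x/2$ for every $\pi$.

Use these weights as the match values, and let $p$ be given by Lemma~\ref{lem:fixed}. By \eqref{eq:lp} and \eqref{eq:explicit},
\[
r\cdot x\le\sum_{i,j}(p_i+p_j)x_{ij}+\sum_j\int_0^\infty\sum_{i\in H_j(z)}x_{ij}\,dz\le\sum_i\lambda_ip_i+U(p)=2U(p).
\]
With ties broken by type and then by age, Step~2 is a list algorithm $\pi$. Theorem~\ref{thm:finite} gives $r\cdot y^\pi\ge U(p)\ge r\cdot x/2$, a contradiction. \qed
\end{proof}

\end{document}
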